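# Compact Bonnet pairs: no embedded pairs, and immersed pairs in every large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Bonnet pair consists of two non-congruent immersions of a surface into $\mathbb R^3$ with the same metric and the same mean curvature. We prove that two closed embedded surfaces never form a Bonnet pair. In fact the conformal structure and the mean curvature half-density determine a closed embedded surface up to similarity. We also construct real-analytic compact immersed Bonnet pairs of every sufficiently large genus. Previously only tori were known.

## 1. Introduction

Let $\Sigma$ be a closed, connected, oriented surface. For a smooth immersion $f:\Sigma\to\mathbb R^3$, let $N$ be the oriented unit normal and $H=\frac12\operatorname{tr}dN$. The *mean curvature half-density* is $U=H|df|$. If $f_1,f_2$ induce the same conformal structure, with $|df_2|=e^u|df_1|$, then $U_1\ge U_2$ means $H_1\ge e^uH_2$.

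Bonnet asked whether the metric and $H$ determine $f$. Kamberov [K] stated the conjecture that they do for closed surfaces with non-constant $H$, together with a modified conjecture within a regular homotopy class. He also proposed the conformal structure, the half-density and the regular homotopy class as the natural data for a surface.

**Known results.**

- Lawson and Tribuzy [LT] showed that there are no Bonnet pairs of genus 0. They also showed that a metric and a non-constant $H$ admit at most two non-congruent immersions.
- Uniqueness holds under additional hypotheses, for example for surfaces of revolution and for isothermic surfaces with non-constant $H$ [RH, K, Sa, JMN].
- It follows from Hijazi and Montiel [HM] that an embedding with $H>0$ has no Bonnet mate inducing the same spin structure.
- Bobenko, Hoffmann and Sageman-Furnas [BHS] disproved the general conjecture by constructing Bonnet pairs of immersed analytic tori.

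This left two basic questions. Can a compact Bonnet pair be embedded? Can it have genus greater than one? The second is listed as open as recently as October 2026 [SV, Remark 18]. We answer both.

**Theorem A.** *Let $f_1,f_2:\Sigma\to\mathbb R^3$ be embeddings inducing the same conformal structure. Suppose that $U_1=U_2$, or that both normals point outward and $U_1\ge U_2$. Then $f_1$ and $f_2$ differ by an orientation-preserving similarity. In particular, two embeddings with the same metric and mean curvature differ by a rigid motion.*

There is no assumption on the genus, the isotopy classes, the spin structures or the sign of $H$. Within a regular homotopy class, it is enough that one surface be embedded. Identify $\mathbb R^3$ with the imaginary quaternions.

**Theorem B.** *If $f:\Sigma\to\mathbb R^3$ is an embedding, every smooth $\kappa:\Sigma\to\mathbb H$ with $df\wedge d\kappa=0$ is constant. Consequently, an immersion that is regularly homotopic to $f$ and has the same conformal structure and half-density is similar to $f$.*

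In the notation of [K], this says that $\dim_{\mathbb H}\ker(D-U)=1$ for every embedding. For constant $H$, the choice $\kappa=N-Hf$ recovers Alexandrov's soap bubble theorem.

**Theorem C.** *For every sufficiently large $g$, the closed oriented surface of genus $g$ has two real-analytic immersions $f^\pm$ into $\mathbb R^3$ with the same metric and the same non-constant mean curvature, such that $f^-\ne\mathcal I\circ f^+$ for every isometry $\mathcal I$ of $\mathbb R^3$.*

We construct pairs of genus $m(n-1)$ for each $m\ge2$ and all large $n$. The other large genera come from unbranched covers. The pairs have a symmetry: $f^-$ is the mirror image of a nontrivial reparametrization of $f^+$.

We do not settle the remaining small genera. We also do not decide whether an embedding can have a self-intersecting mate in a different regular homotopy class.

**Methods.** For Theorem A we glue one side of $f_1$ to the other side of $f_2$ and adapt Witten's spinor argument [W]. When the metrics agree, this is close to the rigidity case of the positive mass theorem with corners [Mi, ST]. Under our hypothesis the glued metric can be discontinuous, and the transmission problem need not be self-adjoint.

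For Theorem C we derive a formula of Sym–Bobenko type for Bonnet pairs and combine it with the loop group method of [DPW]. Solving a monodromy problem by the implicit function theorem in a Wiener algebra is an idea of Traizet [T]. Using the reciprocal of the genus as the small parameter is due to Heller, Heller and Traizet [HHT]. Sections 5–7 are independent of Sections 2–4.

## 2. Quaternionic identities

Let $e_1,e_2,e_3$ be the imaginary units of $\mathbb H$ and put $D=\sum e_j\partial_j$. The operator $D$ is formally self-adjoint and $D^2=-\Delta$. Expanding both sides gives
$$d(\bar\Phi\,dx\wedge d\Phi)=(|D\Phi|^2-|\nabla\Phi|^2)\,\mathrm{vol}.$$
For an immersion $f$ put
$$Q_f(\phi,\chi)=\operatorname{Re}\int_\Sigma\bar\phi\,df\wedge d\chi,\qquad Q_f(\phi)=Q_f(\phi,\phi).$$
This form is symmetric by Stokes' theorem, and it is continuous on $H^{1/2}(\Sigma)$.

Suppose $f$ is an embedding. Let $\Omega^\pm(f)$ be the closures of the two complementary domains, with $N$ pointing into $\Omega^+$. For $\Omega=\Omega^\pm$, let $\mathcal H(\Omega)$ be the completion of the compactly supported functions, smooth up to the boundary, in the norm
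$$\|\nabla\Phi\|_{L^2(\Omega)}+\|\Phi\|_{L^2(\Omega\cap B)}.$$
Here $B$ is a large ball containing the surface. We have $H^1(\Omega)\subset\mathcal H(\Omega)\subset L^6(\Omega)$.

Stokes' theorem and density give the spinorial Reilly formula (compare [HMZ]):
$$\int_{\Omega^\mp}\big(|D\Phi|^2-|\nabla\Phi|^2\big)=\pm Q_f(\Phi).\tag{1}$$
It holds when $\Phi$ is an element of $\mathcal H$ plus a smooth function that is constant near infinity. It also holds for sections of $\mathbb H\otimes L$, where $L$ is a flat real line bundle with structure group $\{\pm1\}$.

Now let $f_1,f_2$ be immersions with $|df_2|=e^u|df_1|$. There is a map $R:\Sigma\to SO(3)$ with $df_2=e^uR\,df_1$ and $N_2=RN_1$. Locally $e^uRx=\bar\kappa x\kappa$, for a nowhere vanishing quaternionic function $\kappa$ that is unique up to sign. The next formula is from [KPP].

**Lemma 1.** *The 2-form $\rho=\bar\kappa\,df_1\wedge d\kappa$ equals $e^u(H_1-e^uH_2)\,dA_1$.*

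*Proof.* Differentiating $df_2=\bar\kappa\,df_1\kappa$ gives $\bar\rho=\rho$. Every immersion satisfies $df\,N=-N\,df$ and $df\wedge dN=2HN\,dA$. Since $N_2=\kappa^{-1}N_1\kappa$,
$$2H_2N_2\,dA_2=df_2\wedge dN_2=-2\rho N_2+2e^uH_1N_2\,dA_1.$$
Finally, $dA_2=e^{2u}dA_1$. ∎

## 3. Proof of Theorem B

Extend $\kappa$ to a smooth compactly supported function $\hat\kappa$ on $\mathbb R^3$. By the Fourier transform, $D:\dot H^1(\mathbb R^3)\to L^2(\mathbb R^3)$ is an isomorphism. Solve
$$D\Psi=-1_{\Omega^-}D\hat\kappa.$$
Put $\Phi^-=\Psi+\hat\kappa$ on $\Omega^-$ and $\Phi^+=\Psi$ on $\Omega^+$. Both are annihilated by $D$. Since $Q_f(\,\cdot\,,\kappa)=0$, formula (1) gives
$$-\|\nabla\Phi^-\|^2-\|\nabla\Phi^+\|^2=Q_f(\Psi+\kappa)-Q_f(\Psi)=0.$$
So $\Phi^\pm$ are constant, and so is $\kappa=(\Phi^--\Phi^+)|_\Sigma$.

For the second statement, let $f_t$, $1\le t\le2$, be a regular homotopy with $f_1=f$. The linear maps sending $(df_1,N_1)$ to $(df_t,N_t)$ form a homotopy in $GL_3^+(\mathbb R)$. Taking orthogonal parts shows that $R$ is null-homotopic, so $\kappa$ is globally defined. By Lemma 1, $U_1=U_2$ gives $df\wedge d\kappa=0$. Hence $\kappa$ is constant and $f_2=\bar\kappa f\kappa+\text{const}$. ∎

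## 4. Proof of Theorem A

Put $\Omega_1=\Omega^-(f_1)$ and $\Omega_2=\Omega^+(f_2)$. We may assume that at least one of them is unbounded. This is automatic for outward normals, and when $U_1=U_2$ it can be arranged by exchanging $f_1$ and $f_2$. In both cases $\rho\ge0$.

**Step 1: the sign of $\kappa$.** Glue $\Omega_1$ to $\Omega_2$ along $\Sigma$ and add a point at each end. The result is a closed orientable 3-manifold, which is parallelizable by Stiefel's theorem.

Over $\Omega_1\cup_\Sigma\Omega_2$, its tangent bundle is isomorphic to two trivial bundles clutched by $R$. A trivialization therefore gives maps $R_j:\Omega_j\to SO(3)$ with $R=R_2R_1^{-1}$ on $\Sigma$. Let $L_j$ be the flat real line bundle associated with the pullback of $S^3\to SO(3)$ by $R_j$. Then $\kappa$ is a global section of $\mathbb H\otimes L_1\otimes L_2$ over $\Sigma$. The bundles $L_j$ are trivial near infinity.

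**Step 2: an energy identity.** For a smooth function $t>0$ on $\Sigma$, let
$$\mathcal E_t=\{(\Phi_1,\Phi_2):\ \Phi_j\in\mathcal H(\Omega_j;\mathbb H\otimes L_j),\ \ \Phi_1=t\kappa\Phi_2\text{ on }\Sigma\}.$$
The Leibniz rule gives $Q_{f_1}(\kappa\phi)=Q_{f_2}(\phi)+\int_\Sigma|\phi|^2\rho$. So for $\Phi\in\mathcal E_1$, formula (1) gives
$$\|D\Phi\|^2=\|\nabla\Phi\|^2+\int_\Sigma|\Phi_2|^2\rho\ \ge\ \|\nabla\Phi\|^2.\tag{2}$$

A parallel element of $\mathcal E_1$ vanishes on an unbounded $\Omega_j$, and hence on both domains. By Rellich's lemma, $\|\nabla\Phi\|$ is therefore an equivalent norm on $\mathcal E_1$. Thus $D:\mathcal E_1\to L^2$ is injective with closed range.

**Step 3: surjectivity.** Take $t=|\kappa|$. Extend it to a positive smooth function on $\Omega_1$ that equals 1 outside a compact set. Multiplying $\Phi_1$ by $t$ is an isomorphism $\mathcal E_1\to\mathcal E_t$, and it commutes with $D$ up to a compact operator. Hence $D:\mathcal E_t\to L^2$ is semi-Fredholm, has finite-dimensional kernel, and has the same index as $D|_{\mathcal E_1}$. It suffices to show that this index is nonnegative.

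Let $\chi\in L^2$ be orthogonal to $D\mathcal E_t$. Away from $\Sigma$ we have $D\chi=0$. So $\chi$ is harmonic there, and it lies in $H^1$ outside any neighbourhood of $\Sigma$.

Near a point of $\Sigma$, use coordinates $(y,s)$ defined by
$$x_1=f_1(y)+sN_1(y)\quad(s\le0),\qquad x_2=f_2(y)+s|\kappa(y)|^2N_2(y)\quad(s\ge0).$$
Put $\kappa'=|\kappa|\kappa$. Represent $\Phi$ by the function $\phi$ equal to $\kappa'^{-1}\Phi_1$ for $s<0$ and to $\Phi_2$ for $s>0$. Represent $\chi$ by $w$ in the same way. The transmission condition of $\mathcal E_t$ says that $\phi$ has no jump.

Since $D\Phi\,\mathrm{vol}=\frac12dx\wedge dx\wedge d\Phi$, orthogonality gives
$$\operatorname{Re}\int\bar w\,(\omega\wedge d\phi+b\,\phi)=0$$
for every test function $\phi$. Here $b$ is a bounded 3-form, and
$$\omega=\tfrac12\bar\kappa'\,dx_1\wedge dx_1\,\kappa'\quad(s<0),\qquad \omega=\tfrac12dx_2\wedge dx_2\quad(s>0).$$

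At $s=0$ we have $dx_2=\bar\kappa\,dx_1\kappa$, including in the $s$-direction. The two expressions for $\omega$ therefore agree there, and $\omega$ is Lipschitz. So $w$ is a weak $L^2$ solution of a first-order elliptic system with Lipschitz principal coefficients and bounded lower-order coefficients. Friedrichs' mollifier lemma and the elliptic estimate give $w\in H^1_{\rm loc}$.

Thus $\chi\in\mathcal E_t$ and $D\chi=0$. The cokernel embeds in the kernel, so the index is nonnegative. Hence $D:\mathcal E_1\to L^2$ is onto.

**Step 4: conclusion.** Let $\Phi_0$ be smooth, zero near $\Sigma$, and a nonzero constant near each end. Choose $\Psi\in\mathcal E_1$ with $D\Psi=-D\Phi_0$. Identity (2) also holds for $\Phi=\Phi_0+\Psi$, so $\nabla\Phi=0$.

The section $\Phi$ is nonzero on an unbounded domain, and hence on both domains. So $\kappa=\Phi_1\Phi_2^{-1}$ is locally constant. Therefore $e^uR$ is constant, and $f_2$ is similar to $f_1$. If the metrics agree, then $e^u=1$. ∎

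## 5. A formula for Bonnet pairs

From now on $\mathbb R^3=\mathfrak{su}(2)$, with $|X|^2=\det X$. A dagger denotes the conjugate transpose, and a dot denotes $\partial_\lambda$. Put
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad E_0=\begin{pmatrix}0&1\\0&0\end{pmatrix}.$$

**Lemma 2.** *Let $F(z,\lambda)\in SL_2(\mathbb C)$ satisfy*
$$F^{-1}dF=\lambda^{-1}\varphi\,dz+\alpha+\lambda\,\sigma_3\varphi^\dagger\sigma_3\,d\bar z,\tag{3}$$
*where $\varphi$ is nilpotent and nowhere zero, $\alpha^\dagger=-\sigma_3\alpha\sigma_3$, and neither depends on $\lambda$. At a fixed $\lambda=r>0$, let $S=r\dot FF^{-1}$, and let $Y$ be the trace-free part of $F\sigma_3F^\dagger$. Then*
$$f^\pm=\pm(S-S^\dagger)-\frac{2i}{r+r^{-1}}\,Y\tag{4}$$
*are conformal immersions with the same metric and the same mean curvature.*

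*Proof.* Locally write $\varphi=vv^TJ$ with $v\in\mathbb C^2\setminus\{0\}$. Put
$$u_1=r^{-1/2}Fv,\qquad u_2=r^{1/2}(F^\dagger)^{-1}\sigma_3v,\qquad h=v^\dagger\sigma_3v=u_2^\dagger u_1\in\mathbb R.$$
Using (3), and $G^TJG=J$ for $G\in SL_2(\mathbb C)$, we obtain
$$S_z=-u_1u_1^TJ,\qquad (S^\dagger)_z=-u_2u_2^TJ,\qquad (F\sigma_3F^\dagger)_z=-(r+r^{-1})u_1u_2^TJ.$$
The trace-free part of $XJ$ is $\frac12(X+X^T)J$. Hence
$$f^\pm_z=\psi_\pm\psi_\pm^TJ,\qquad \psi_+=u_2+iu_1,\quad\psi_-=u_1+iu_2.\tag{5}$$
So $f^\pm$ is conformal, with metric $|\psi_\pm|^4|dz|^2$. Since $h$ is real, $|\psi_\pm|^2=|u_1|^2+|u_2|^2>0$. The metrics are therefore equal and nondegenerate.

Let $\alpha''$ be the $d\bar z$-coefficient of $\alpha$. The $\lambda^{-1}$ term of the integrability condition for (3) is $\varphi_{\bar z}+[\alpha'',\varphi]=0$, or equivalently $v_{\bar z}+\alpha''v=0$. It follows that
$$(u_1)_{\bar z}=hJ\bar u_2,\qquad (u_2)_{\bar z}=hJ\bar u_1,\qquad(\psi_\pm)_{\bar z}=ihJ\bar\psi_\pm.$$
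Therefore
$$f^\pm_{z\bar z}=h|\psi_\pm|^2N(\psi_\pm),\qquad N(\psi)=i\big(2\psi\psi^\dagger/|\psi|^2-I\big).$$
The vector $N(\psi_\pm)$ is a unit normal of $f^\pm$. Its orientation relative to $(f^\pm_x,f^\pm_y)$ is the same for both signs, because $\mathbb C^2\setminus\{0\}$ is connected. Both mean curvatures thus equal $2h/|\psi_\pm|^2$, up to one common sign. ∎

**Loop groups.** Let $\mathcal W$ be the Banach algebra of series $\sum x_k\lambda^k$ with $\sum2^{|k|}|x_k|<\infty$. Let $\mathcal W^+$ be the subalgebra without negative powers. A subscript $\mathbb R$ means that the coefficients are real. Set
$$X^*(\lambda)=\sigma_1\overline{X(-1/\bar\lambda)}\sigma_1,$$
$$\mathcal G=SL_2(\mathcal W),\qquad\mathcal G^+=SL_2(\mathcal W^+),\qquad\mathcal U=\{X\in\mathcal G:X^*=X\}.$$
Then $\mathcal U\cap\mathcal G^+=SU(1,1)$, and conjugation by $\sigma_1$ or $\sigma_3$ preserves both subgroups.

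If $X_-$ is the part of $X\in\mathfrak{sl}_2(\mathcal W)$ with negative powers, then $X-(X_-+X_-^*)$ has no negative powers. So multiplication $\mathcal U\times\mathcal G^+\to\mathcal G$ is a submersion. Its image $\mathcal U\mathcal G^+$ is open, and it has real-analytic local sections.

Call a holomorphic map $\Phi$ from a plane domain to $\mathcal G$ *admissible* if:

- it takes values in $\mathcal U\mathcal G^+$;
- $\lambda\Phi^{-1}\Phi_z$ has entries in $\mathcal W^+$, and its value at $\lambda=0$ is nilpotent and nowhere zero.

An admissible map factors locally as $\Phi=FP$, with $F\in\mathcal U$ and $P\in\mathcal G^+$ real-analytic. The form $F^{-1}dF=P\Phi^{-1}d\Phi P^{-1}-dP\,P^{-1}$ is $*$-invariant, so it has the form (3). For any constant $K\in SL_2(\mathbb C)$, Lemma 2 therefore applies to $KF$.

Formula (4) is invariant under right multiplication by $SU(1,1)$-valued functions. So $f^\pm$ depend only on $K$ and on $\Phi$ modulo $\mathcal G^+$.

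## 6. The monodromy problem

Fix an integer $m\ge2$ and put $\nu_1=1$, $\nu_2=m$. The unknowns are real numbers $p_1,p_2,\mu,r$ and matrices
$$A_j=\begin{pmatrix}a_j&b_j\\c_j&-a_j\end{pmatrix}\in\mathfrak{sl}_2(\mathcal W^+_{\mathbb R}),\qquad j=1,2.$$
They will be close to the *central values*
$$A_1=\begin{pmatrix}0&1\\\lambda^2&0\end{pmatrix},\quad A_2=m\begin{pmatrix}0&\lambda^2\\1&0\end{pmatrix},\quad p_1=\tfrac1{\sqrt3},\quad p_2=\sqrt3,\quad\mu=\tfrac1{\sqrt m},\quad r=1.$$

### 6.1 The potential

Define the following elements of $\mathcal W^+_{\mathbb R}$:
$$t_j=\frac{2a_j}{1+p_j^2},\qquad x_j=\frac{2p_jb_j}{\mu(1+p_j^2)},\qquad y_j=\frac{2p_j\mu c_j}{1+p_j^2},$$
$$l=a_1+a_2,\qquad k=-2l-\sum_j(x_j+y_j-2t_j),$$
$$\delta=\sum_j(x_j-y_j),\qquad \tau=-k-l-2\sum_j\Big(t_j+\frac{x_j+y_j-2t_j}{1+p_j^2}\Big).$$
The matrix $E=\begin{pmatrix}i&\mu\\1/\mu&-i\end{pmatrix}$ is nilpotent, with kernel spanned by $(i\mu,1)^T$. Put
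$$\theta=\sum_j\Big(\frac{A_j}{z-p_j}+\frac{\sigma_3A_j\sigma_3}{z+p_j}\Big)+\Big(\frac k{(z-i)^2}+\frac{il}{z-i}\Big)E+\Big(\frac k{(z+i)^2}-\frac{il}{z+i}\Big)\bar E.$$
The residues sum to zero, so $\theta\,dz$ is regular at $\infty$. Pulling $\theta\,dz$ back by $z\mapsto-z$ conjugates it by $\sigma_3$. Also $\overline{\theta(\bar z,\bar\lambda)}=\theta(z,\lambda)$.

At the central values, $k(0)=-\sqrt{3m}$ and
$$\theta|_{\lambda=0}=\frac{4\sqrt{3m}}{(z^2+1)^2}\begin{pmatrix}z&-\mu\dfrac{z^2(z^2-3)}{3z^2-1}\\[2mm]\dfrac{3z^2-1}{\mu(z^2-3)}&-z\end{pmatrix}.\tag{6}$$
The corresponding 1-form has no zeros on $\mathbb P^1$.

For small real $\varepsilon$, let $\Phi$ be the multivalued solution of
$$d\Phi=\varepsilon\lambda^{-1}\Phi\,\theta\,dz,\qquad\Phi|_{z=0}=I.$$

Near $z=i$, put $\zeta=z-i$ and write $\theta=(k\zeta^{-2}+il\zeta^{-1})E+Z(\zeta)$ with $Z$ holomorphic. Then
$$\operatorname{tr}(EZ)=\sum_j\frac{4ia_jz+2p_j(b_j/\mu+\mu c_j)}{z^2-p_j^2}+\frac{4k}{(z+i)^2}-\frac{4il}{z+i}=i\tau\zeta+O(\zeta^2).$$
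So $Z(0)$ preserves $\ker E$. Applying it to $(i\mu,1)^T$ shows that the eigenvalue is $i\delta/2$. Hence $[Z(0),E]=i\delta E$.

Put $s=\varepsilon k/\lambda$ and write $\Phi=\Psi\exp(-sE/\zeta)$. Since $EZE=\operatorname{tr}(EZ)E$,
$$\Psi^{-1}\Psi_\zeta=\frac\varepsilon\lambda\Big(\frac{il}\zeta E+Z+\frac s\zeta[Z,E]-\frac{s^2}{\zeta^2}\operatorname{tr}(EZ)E\Big).$$
Thus $\Psi$ is holomorphic at $z=i$ provided that
$$l+s\delta-s^2\tau=0.\tag{7}$$
In that case $\Phi$ has no monodromy around $i$, and by symmetry none around $-i$.

### 6.2 The equations

Let $M_1$ and $M_0$ be the monodromies of $\Phi$ along the positively oriented circles $|z-\frac12|=\frac12$ and $|z-1|=1$, based at 0. Put $M_2=M_1^{-1/2}M_0M_1^{-1/2}$. For $j=1,2$, the matrix $M_j$ is conjugate to the local monodromy at $p_j$. Write
$$M_j=\exp(2\pi i\varepsilon B_j),\qquad j=0,1,2.$$

The $B_j$ depend analytically on the unknowns and on $\varepsilon$, including at $\varepsilon=0$. There
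$$B_1=A_1/\lambda,\qquad B_2=A_2/\lambda,\qquad B_0=B_1+B_2.$$
Complex conjugation reverses both circles, so $\overline{M_j(\bar\lambda)}=M_j(\lambda)^{-1}$ for $j=0,1,2$. Hence the entries $B_j^{\alpha\beta}$ lie in $\mathcal W_{\mathbb R}$.

For $x\in\mathcal W^+$ put $x^\flat=(x-x(0))/\lambda$. We impose the following equations.

- **(a)** $\tau(0)=0$, $\ (\delta-\varepsilon k\tau^\flat)(0)=0$, and $\theta^{12}|_{z=0,\lambda=0}=0$.
- **(b)** $l+\varepsilon k(\delta-\varepsilon k\tau^\flat)^\flat=0$.
- **(c)** $a_j^2+b_jc_j\equiv\nu_j^2\lambda^2 \pmod{\lambda^3}$ for $j=1,2$.
- **(d)** $B_1^{11}(\lambda)-B_1^{11}(-1/\lambda)=0$, and $B_j^{12}(\lambda)+B_j^{21}(-1/\lambda)=0$ for $j=0,1$.
- **(e)** At $\lambda=r$: $\ B_1^{11}=\dot B_1^{11}=0$ and $B_1^{12}B_2^{21}-B_1^{21}B_2^{12}=0$.

The first equation of (d) takes values in the subspace of $\mathcal W_{\mathbb R}$ that is anti-invariant under $\lambda\mapsto-1/\lambda$. The other two take values in $\mathcal W_{\mathbb R}$, and (b) takes values in $\mathcal W^+_{\mathbb R}$.

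**Lemma 3.** *For all small $\varepsilon$, the system (a)–(e) has a solution within $O(\varepsilon)$ of the central values.*

*Proof.* The central values solve the system at $\varepsilon=0$. We show that the linearization there is invertible.

At $\varepsilon=0$, equations (b) and (d) are linear. Comparing coefficients shows that they define a surjective map, with kernel
$$a_1=-a_2=\alpha_0(1-\lambda^2)+\alpha_1\lambda,\qquad b_j=\beta_j+\eta_j\lambda+\gamma_j\lambda^2,\qquad c_j=\gamma_j-\eta_j\lambda+\beta_j\lambda^2.$$
Together with $p_1,p_2,\mu,r$, this leaves twelve real variables. Equations (a), (c), (e) are twelve real equations. It remains to show that their linearization is injective, so consider a variation in its kernel.

The first two equations of (e) force the variations of $\alpha_0$ and $\alpha_1$ to vanish. Next,
$$b_jc_j\equiv\beta_j\gamma_j+\eta_j(\gamma_j-\beta_j)\lambda+(\beta_j^2+\gamma_j^2-\eta_j^2)\lambda^2\pmod{\lambda^3}.$$
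The central values of $(\beta_j,\eta_j,\gamma_j)$ are $(1,0,0)$ and $(0,0,m)$. So (c) forces the variations of these six variables to vanish.

With the $A_j$ now fixed, the last expression in (e) is $m(r^{-2}-r^2)$. So the variation of $r$ vanishes.

Finally, put $q=y_2(0)/x_1(0)$. This is $\mu^2$ times a positive function of $p_1,p_2$, so we may use $(q,p_1,p_2)$ as coordinates. Up to nonzero factors, the three expressions in (a) are
$$\frac{p_1^2-1}{p_1^2+1}+q\,\frac{p_2^2-1}{p_2^2+1},\qquad 1-q,\qquad 1-p_1^{-2}+2q.$$
Their Jacobian at $(1,1/\sqrt3,\sqrt3)$ is nonsingular. The implicit function theorem completes the proof. ∎

**Lemma 4.** *For small $\varepsilon\neq0$ the solution has the following properties.*

1. *Equation (7) holds, and $\theta|_{\lambda=0}$ is nilpotent.*
2. *The monodromy group of $\Phi$ lies in $\mathcal U$.*
3. *$A_j^2=\nu_j^2\lambda^2I$ for $j=1,2$.*
4. *There is a constant diagonal matrix $K=I+O(\varepsilon)$ in $SL_2(\mathbb R)$ with $KB_j(r)K^{-1}=\nu_j\sigma_1$ for $j=1,2$. For every monodromy $M$, the loop $G=KMK^{-1}$ satisfies*
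$$G(r)\in SU(2),\qquad\dot GG^{-1}(r)\ \text{is Hermitian}.\tag{8}$$

*Proof.* 1. Equations (a) and (b) give (7). Consider the quadratic differential $\det\theta\,dz^2$ at $\lambda=0$. It is regular at $\pm i$ because $\tau(0)=0$, and by (c) it has at most simple poles at $\pm p_j$. It is therefore a constant multiple of
$$\frac{dz^2}{(z^2-p_1^2)(z^2-p_2^2)}.$$
At $z=0$ the diagonal of $\theta$ vanishes by symmetry, and $\theta^{12}=0$ by (a). So the constant is zero.

2. The circle defining $M_0$ and its image under $z\mapsto-z$ together enclose all four points $\pm p_j$. There is no monodromy at $\pm i$ or $\infty$, so $M_0\sigma_3M_0\sigma_3=I$. Thus $B_0$ is off-diagonal.

Now (d) says that $B_j^*=-B_j$ for $j=0,1$, so $M_0,M_1\in\mathcal U$. These matrices and their conjugates by $\sigma_3$ generate the monodromy group.

3. We also have $M_2\in\mathcal U$. So for $j=1,2$ the function $\det B_j$ is invariant under $\lambda\mapsto-1/\lambda$. Comparing eigenvalues of local monodromies gives $\det B_j=\lambda^{-2}\det A_j$. By (c), this function has no negative powers and has constant term $-\nu_j^2$. Invariance forces it to be constant.

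4. Work modulo $(\lambda-r)^2$. The matrices $B_0,B_1$ are off-diagonal, so $\sigma_3M_2\sigma_3\equiv M_2^{-1}$ and $B_2$ is off-diagonal too. Hence
$$B_j\equiv\nu_j\begin{pmatrix}0&q_j\\1/q_j&0\end{pmatrix},\qquad j=1,2,$$
where $q_j$ is real for real $\lambda$ and $q_j(r)=1+O(\varepsilon)$. By (e), $q_1(r)=q_2(r)$.

Take $K=\operatorname{diag}(q_1(r)^{-1/2},q_1(r)^{1/2})$. For some real numbers $s_j$,
$$KB_jK^{-1}\equiv\nu_j\,e^{s_j(\lambda-r)\sigma_3}\,\sigma_1\,e^{-s_j(\lambda-r)\sigma_3}.$$
For real $t$, the loop $G=Ke^{itB_j}K^{-1}$ is therefore unitary at $r$, and there $\dot GG^{-1}=s_j(\sigma_3-G\sigma_3G^{-1})$. So it satisfies (8). Property (8) is preserved under products, inverses and conjugation by $\sigma_3$. Since $M_0=M_1^{1/2}M_2M_1^{1/2}$, it holds for every monodromy. ∎

## 7. Proof of Theorem C

Take $\varepsilon=1/(2mn)$ with $n$ large. Put $n_1=mn$ and $n_2=n$, so that $\varepsilon\nu_j=1/(2n_j)$. All estimates below are uniform in $n$.

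### 7.1 The closed surface

Send each loop in $\mathbb P^1\setminus\{\pm p_1,\pm p_2\}$ to the class of $KM(r)K^{-1}$ in $SU(2)/\{\pm I\}$, where $M$ is its monodromy. By Lemma 4, the image is cyclic of order $mn$. A small loop around $\pm p_j$ has image of order $n_j$.

Let $\Sigma\to\mathbb P^1$ be the compact connected branched cover defined by the kernel. By Riemann–Hurwitz,
$$2g-2=-2mn+2(mn-1)+2m(n-1),\qquad\text{so}\qquad g=m(n-1).$$

Along a closed loop in $\Sigma$, the frame $KF$ is multiplied on the left by a loop $G$ with $G(r)=\pm I$ and $\dot GG^{-1}(r)$ Hermitian. This changes neither $Y$ nor $S-S^\dagger$. So (4) is single-valued on $\Sigma$.

We now show that near every point of $\Sigma$, including the points over the poles, $\Phi$ agrees modulo $\mathcal G^+$ with an admissible map. By Lemma 4(2), it suffices to check one branch over each point of $\mathbb P^1$.

### 7.2 Regularity

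Fix small disjoint discs around the central positions of the six poles.

**Outside the discs.** A branch reached along a path of bounded length satisfies $\Phi=I+O(\varepsilon)$. It is admissible by (6) and Lemma 4(1).

Inside the discs we use the homomorphism
$$\iota:SL_2(\mathbb C)\to\mathcal G,\qquad\iota\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}a&b/\lambda\\c\lambda&d\end{pmatrix},$$
and we use the same symbol for its differential. It maps $SU(2)$ into $\mathcal U$ and lower triangular matrices into $\mathcal G^+$. By Gram–Schmidt, $\iota(SL_2(\mathbb C))\subset\iota(SU(2))\,\mathcal G^+$. Since $SU(2)$ is compact and $\mathcal U\mathcal G^+$ is open, there is a neighbourhood $\mathcal N$ of $I$ in $\mathcal G$ such that
$$\mathcal N\cdot\iota(SL_2(\mathbb C))\subset\mathcal U\mathcal G^+.\tag{9}$$

**Near $z=i$.** We have $\Phi=\Psi\exp(-\varepsilon kE/(\lambda\zeta))$ with $\Psi$ holomorphic. On the boundary circle $\Psi=I+O(\varepsilon)$, so the same holds on the disc. Modulo $\mathcal G^+$ we may replace $k$ by $k(0)$.

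Because $m\ge2$, the number $\mu$ stays below and away from 1. So $\ker E$ is a negative line for the Hermitian form $\sigma_3$. The group $SU(1,1)$ acts transitively on such lines. Hence
$$E=c\,CE_0C^{-1},\qquad C\in SU(1,1)\sigma_1,\quad c\ne0,$$
with $C$ and $c$ continuous in $\mu$. Conjugation by $C$ preserves $\mathcal U$ and $\mathcal G^+$.

Put $w=-\zeta/(\varepsilon ck(0))$ and note that
$$\begin{pmatrix}1&1/w\\0&1\end{pmatrix}=\Gamma(w)\begin{pmatrix}w&0\\1&1/w\end{pmatrix},\qquad\Gamma(w)=\begin{pmatrix}0&1\\-1&w\end{pmatrix}.$$
So $\Phi$ agrees modulo $\mathcal G^+$ with
$$\tilde\Phi=\Psi\,C\iota(\Gamma(w))C^{-1}.$$
This map is holomorphic on the whole disc, and by (9) it takes values in $\mathcal U\mathcal G^+$.

A holomorphic $\mathcal G^+$-valued gauge preserves the second admissibility condition. So that condition holds for $\zeta\ne0$. By continuity it holds at $\zeta=0$ as well, except possibly for the non-vanishing.

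For the non-vanishing, note that $\Gamma^{-1}d\Gamma=-E_0\,dw$. At $\zeta=0$, the $\lambda^{-1}$-coefficient of $\tilde\Phi^{-1}\tilde\Phi_\zeta$ is therefore
$$\frac{CE_0C^{-1}}{\varepsilon ck(0)}+O(\varepsilon)\ne0.$$
Thus $\tilde\Phi$ is admissible.

**Near $z=p_1$.** Use the coordinate $w$ on $\Sigma$ with $w^{n_1}=z-p_1$, so that $|w|<1$. Put $\hat A=A_1/\lambda$. Then $\hat A^2=I$ by Lemma 4(3). The Frobenius method gives
$$\Phi=C_0\,(z-p_1)^{\varepsilon\hat A}\,\Pi(z)=C_0\,w^{\hat A/2}\,\Pi(z),\qquad\Pi=I+O(\varepsilon|z-p_1|).$$
The estimate is uniform because the recursion only inverts the operators $j+\varepsilon\operatorname{ad}\hat A$ for $j\ge1$, and their inverses have norm at most $2/j$. Evaluating at a point of the boundary circle gives $C_0=I+O(\varepsilon)$.

We have
$$w^{\hat A/2}=\tfrac12w^{1/2}(I+\hat A)+\tfrac12w^{-1/2}(I-\hat A).$$
So $\Psi=C_0\,w^{\hat A/2}\,\Pi\,w^{-\hat A/2}$ is single-valued and holomorphic in $w$, and
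$$\Psi=C_0\big(I+O(\varepsilon|w|^{n_1-1})\big).$$
In particular $\Psi=I+O(\varepsilon)$ and $\Psi_w(0)=0$.

The relation $a_1^2+b_1c_1=\lambda^2$ gives $\hat A=P\iota(\sigma_1)P^{-1}$, where
$$P=b_1^{-1/2}\begin{pmatrix}b_1&0\\-a_1&1\end{pmatrix}=I+O(\varepsilon)\in\mathcal G^+.$$
Hence $\Phi=\Psi P\,\iota(w^{\sigma_1/2})P^{-1}$. The second column of $w^{\sigma_1/2}$ is proportional to $(w-1,w+1)^T$. So $\Phi$ agrees modulo $\mathcal G^+$ with
$$\tilde\Phi=\Psi P\,\iota(\Gamma_1(w)),\qquad\Gamma_1(w)=\begin{pmatrix}1/2&w-1\\1/2&w+1\end{pmatrix}.$$
This map is holomorphic across $w=0$, and by (9) it takes values in $\mathcal U\mathcal G^+$. At $w=0$ we have $\tilde\Phi^{-1}\tilde\Phi_w=2E_0/\lambda$. So $\tilde\Phi$ is admissible.

**The other poles.** At $p_2$, the same argument applies to $A_2/(m\lambda)$ after conjugation by $\sigma_1$, with $n_2$ in place of $n_1$. The points $-i,-p_1,-p_2$ follow from the symmetry $z\mapsto-z$.

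By Lemma 2, $f^\pm:\Sigma\to\mathbb R^3$ are real-analytic immersions with the same metric and mean curvature.

### 7.3 Non-congruence

Fix a path from $0$ to $\infty$ outside the discs, and lift it to $\Sigma$. Along it we may take $KF=I+O(\varepsilon)$. Since $r=1+O(\varepsilon)$, formula (5) gives
$$\psi_+=(\sigma_3+i)v+O(\varepsilon|v|),\qquad\psi_-=\sigma_3\psi_++O(\varepsilon|v|).$$
By (6), the line spanned by $v$ is within $O(\varepsilon)$ of $[0:1]$ at $z=0$, and within $O(\varepsilon)$ of $[1:0]$ at $z=\infty$.

In particular $h=v^\dagger\sigma_3v$ changes sign, so $H$ is not constant. This also excludes an orientation-reversing congruence, which would force $H=-H$.

An orientation-preserving congruence would give $\psi_-=V\psi_+$ along the path, for a constant $V\in SU(2)$. Evaluating at the two endpoints gives $V=\sigma_3+O(\varepsilon)$. For small $\varepsilon$ this contradicts $\det V=1$.

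### 7.4 All large genera

The cases $m=2$ and $m=3$ give pairs with $g-1=2n-3$ and $g-1=3n-4$, for all large $n$. Pulling back to a connected unbranched cover multiplies $g-1$ by any prescribed positive integer, and it preserves all the required properties.

Every sufficiently large integer has a large odd divisor, or a divisor $2^{2j+1}$ with $j$ large. The first has the form $2n-3$ and the second has the form $3n-4$. So every sufficiently large genus occurs. ∎
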